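# Splitting of fast kinks for the sine-Gordon equation on a $\mathcal Y$-junction graph: a description for all time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the collision of a fast kink with the vertex of a star graph for the sine-Gordon equation, under Kirchhoff or weak $\delta$-type vertex conditions. The collision is in general strongly inelastic, and we determine its outcome for all time. Let $A\in(0,2)$ be the linear transmission coefficient of the vertex, with $A\ne\frac12,\frac32$. We prove that the number of kinks sent into each outgoing edge is the integer nearest to $A$, and we compute their asymptotic Lorentz factors. The phase at the vertex follows a Painlevé III transcendent, uniformly in time. On the symmetric $\mathcal Y$-junction, a kink with large Lorentz factor $\gamma$ becomes two kinks with Lorentz factors $(\frac13+o(1))\gamma$, and one third of its energy is radiated. On a symmetric star with five or more edges, every sufficiently fast kink is reflected. The results are stable under small perturbations in the energy space. The main tool is a monotonicity formula which shows that outgoing waves, however large, do not return to the vertex.

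**Key words.** sine-Gordon equation, metric graphs, kink collisions, flux cloning, Painlevé III equation, subharmonic functions.

## 1. Introduction

The stationary states of nonlinear wave equations on metric graphs have been studied in detail. Much less is known about the question that motivated many of these models: what comes out when a soliton runs into a vertex? The vertex destroys translation invariance and, in general, integrability. A collision can also turn a fixed fraction of the energy into radiation, so the solution leaves every small neighborhood of the multi-solitons in the energy norm. This paper answers the question for fast sine-Gordon kinks.

### 1.1 The sine-Gordon equation on a star graph

Consider $N\ge2$ half-lines joined at one vertex, with the equation $\partial_t^2u_j-c_j^2\partial_x^2u_j+\sin u_j=0$, $c_j>0$, on the $j$-th edge. For $N=3$ this is the $\mathcal Y$-junction model of Angulo and Plaza [AP1]. We orient all edges away from the vertex and replace $x$ by $x/c_j$. The model with a $\delta$-interaction of intensity $Z$ becomes
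$$\partial_t^2u_j-\partial_x^2u_j+\sin u_j=0,\qquad x>0,\quad 1\le j\le N,\tag{1.1}$$
$$u_1(t,0)=\dots=u_N(t,0)=:g(t),\qquad \sum_jc_j\,\partial_xu_j(t,0)=Zg(t).\tag{1.2}$$
The value $Z=0$ gives the Kirchhoff condition, which describes a branching Josephson line. Put $W(u)=1-\cos u$ and
$$E_j(t)=\int_0^\infty\Big(\tfrac12(\partial_tu_j)^2+\tfrac12(\partial_xu_j)^2+W(u_j)\Big)dx .$$
The nonlinearity is globally Lipschitz, so the fixed point argument of [AP1] gives global solutions for finite energy data. The quantity $\sum_jc_jE_j+\frac12Zg^2$ is conserved.

### 1.2 Collisions with the vertex

Nakajima, Onodera and Ogawa [NOO] proposed the junction as a logic element that copies a flux quantum, that is, a kink. Gulevich and Kusmartsev [GK] and Caputo and Dutykh [CD] studied this process through simulations and energy balances, and found that a kink crosses when it has enough energy. The rigorous work on junctions and point defects concerns well-posedness and stationary profiles [AP1, AP2, AP3, MP]. We know of no rigorous analysis of the collision.

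The closest results concern the nonlinear Schrödinger equation. Holmer, Marzuola and Zworski [HMZ] described the splitting of a soliton of large velocity $v$ by a delta potential. Adami, Cacciapuoti, Finco and Noja [ACFN] extended this to star graphs. Both descriptions hold for times of order $\log v$. Caliaro and Noja [CN] recently proved that slow solitons are reflected, in a regime where the radiation is small. The long-time asymptotics in [CLL, CL, DP, HL] rely on integrability of the whole problem, on smallness in weighted norms, or on prescribed decaying boundary values. None of these is available here.

A kink brings a further difficulty. The vertex divides a jump of height $2\pi$ into jumps that do not connect vacua. Their relaxation produces radiation at every speed between $0$ and $1$, and its amplitude does not become small as the kink gets faster.

### 1.3 Main results

Let $K(z)=4\arctan e^z$. The incoming kink on the first edge is $\mathbf K(t,x)=K(\gamma(x+vt))$, where $0<v<1$ and $\gamma=(1-v^2)^{-1/2}$. Its energy is $8\gamma$. Define
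$$\mathbf c=\sum_jc_j,\qquad A=\frac{2c_1}{\mathbf c},\qquad A_j=A-\delta_{j1}.$$
We assume throughout that $A\neq\frac12,\frac32$. Let $m$ be the integer nearest to $A$, and put
$$m_j=|m-\delta_{j1}|,\qquad r_{jl}=2|A_j|+1-2l>0\quad(1\le l\le m_j).$$
Finally, let $U$ solve the following form of the Painlevé III equation:
$$U''+\rho^{-1}U'+\sin U=0,\qquad U(0)=2\pi A,\quad U'(0)=0.\tag{1.3}$$

**Theorem 1.1.** *For every $\varepsilon>0$ there is $\delta>0$ with the following property. Let $\gamma\ge1/\delta$ and $|Z|\le\delta$. Let $u$ be a finite energy solution of (1.1)–(1.2) such that*
$$\sum_j\big\|(u_j,\partial_tu_j)(-1)-\delta_{j1}(\mathbf K,\partial_t\mathbf K)(-1)\big\|_{H^1\times L^2(0,\infty)}\le\delta .\tag{1.4}$$
*Then:*

1. *$|g(t)-U(t)|\le\varepsilon$ for all $t\ge\varepsilon$.*
2. *$|E_j(t)/(8\gamma)-A_j^2|\le\varepsilon$ for all $t\ge1$ and all $j$.*
3. *There are positions $x_{jl}(t)$, $1\le l\le m_j$, such that $x_{jl}(t)/t\to v_{jl}\in(0,1)$ as $t\to\infty$. The Lorentz factors $\gamma_{jl}=(1-v_{jl}^2)^{-1/2}$ satisfy $|\gamma_{jl}/\gamma-r_{jl}|\le\varepsilon$, and for all $j$,*
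$$\limsup_{t\to\infty}\ \sup_{x\ge0}\Big|u_j(t,x)-2\pi\delta_{j1}-\operatorname{sgn}(A_j)\sum_{l=1}^{m_j}K\big(\gamma_{jl}(x_{jl}(t)-x)\big)\Big|\le\varepsilon .$$

There are thus three regimes. The table lists the leading-order Lorentz factors of the outgoing kinks.

| Range of $A$ | Final phase at the vertex | First edge | Each other edge |
|---|---|---|---|
| $0<A<\frac12$ | near $0$ | $(1-2A)\gamma$ | none |
| $\frac12<A<\frac32$ | near $2\pi$ | none | $(2A-1)\gamma$ |
| $\frac32<A<2$ | near $4\pi$ | $(2A-3)\gamma$ | $(2A-1)\gamma$ and $(2A-3)\gamma$ |

Since $A_j^2-\sum_lr_{jl}=(A-m)^2$, the fraction of the energy not carried by these kinks tends to $2(A-m)^2/A$. For equal speeds $A=2/N$, which gives the statements in the abstract. In particular, having enough energy to cross does not imply crossing.

**Remark 1.2.** For $Z=0$ the theorem covers the solution that is a pure kink at $t=-\infty$. The functions $\delta_{j1}\mathbf K(t,x)+A_j\mathbf K(t,-x)$ satisfy (1.2), and they solve (1.1) up to an error $O(e^{\gamma vt})$ in $L^2$. For large $\gamma$, a contraction in the norm $\sup_{t\le-1}e^{-\gamma vt/2}\|\cdot\|_{H^1\times L^2}$ corrects them to an exact solution satisfying (1.4).

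The proof has the following steps.

- In §2 we identify the limit $\gamma\to\infty$ on bounded time intervals.
- In §3 we attach to each half-line state a positive measure, which records how its rest mass is distributed in rapidity.
- In §4 we show that the outgoing part of this measure cannot decrease, up to an error that does not accumulate in time. This is the main new tool. It needs no boundary condition, smallness or weights.
- In §5 we combine it with conservation of energy and control the measure at all times and all scales.
- In §6 we recover the kinks from the measure.

The idea of following a linear splitting by the Satsuma–Yajima formula [SY] comes from [HMZ, ACFN]. The Lax pair and the whole-line trace formulas are classical [AKNS, FT]. Logarithms of transmission coefficients were used at low regularity in [KVZ, KT]. The time part of the Lax pair is central to Fokas's method on the half-line; see [HL]. Lemma 6.1 is in the spirit of Remling's theorem on reflectionless limit points [R].

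### On notation

We write $D_\pm=\partial_t\pm\partial_x$, $p=D_+u$, $q=D_-u$ and $s=\sin(u/2)$. Equation (1.1) reads $D_-p=D_+q=-\sin u$. On one edge we set
$$E^+(t,x)=\int_x^\infty\big(\tfrac12q^2+W\big),\qquad E^-(t,x)=\int_x^\infty\big(\tfrac12p^2+W\big).$$
The energy of $[x,\infty)$ is $\frac12(E^++E^-)$. The symbol $\|\cdot\|$ denotes the $L^2$ norm of a function or the operator norm of a matrix.

Points of the upper half-plane $\mathbb H$ are written $\lambda=e^{y+i\theta}$, and $y$ is called the rapidity. We put $\omega=\frac12(\lambda+\lambda^{-1})$ and $k=\frac12(\lambda-\lambda^{-1})$, so that $\operatorname{Im}\omega=\sinh y\sin\theta$ and $\operatorname{Im}k=\cosh y\sin\theta$. A *cone* is a set $\{\sin\theta\ge c\}$ with $c>0$. For a function $F$ on $\mathbb H$ let
$$\overline F(y)=\frac4\pi\int_0^\pi F(e^{y+i\theta})\sin\theta\,d\theta,\qquad \nu[F]=\overline F-\overline F'',$$
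with derivatives taken in the sense of distributions.

In §2 and §5 we consider a sequence of solutions along which $\gamma\to\infty$, $Z\to0$, and the left side of (1.4) tends to $0$. The index $n$ is usually omitted. It suffices to show that, for each $\varepsilon$, the conclusions of Theorem 1.1 hold for large $n$.

## 2. The collision on bounded time intervals

Put $V=U-2\pi m$ and $e=\frac12U'^2+W(U)$.

**Lemma 2.1.** *The limit $I=\lim_{\rho\to\infty}\rho\,e(\rho)$ exists and is finite, and $|V|+|V'|\le C\rho^{-1/2}$.*

*Proof.* Since $e'=-U'^2/\rho$, we have $|V|\le|V(0)|<\pi$. Hence $V^2$, $W(V)$ and $V\sin V$ are comparable. The function $\tilde e=e+VV'/(2\rho)$ equals $e\,(1+O(1/\rho))$ and satisfies
$$\tilde e'=-\frac{V'^2+V\sin V}{2\rho}-\frac{VV'}{\rho^2}.$$
This first gives $\tilde e=O(\rho^{-c})$ for some $c\in(0,1]$. Since $V\sin V=2W(V)+O(V^4)$, it then gives $\tilde e'=-(1+O(\rho^{-c}))\tilde e/\rho$. So $\rho\tilde e$ converges. ∎

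The functions
$$f_j=\delta_{j1}K(\gamma(t+x))+A_jK(\gamma(t-x))$$
solve the free wave equation and satisfy (1.2) with $Z=0$. Let $f_j^0$ be their pointwise limits as $\gamma\to\infty$, which are step functions. Set
$$d^0=\big(U(\sqrt{t^2-x^2})-2\pi A\big)\mathbf 1_{\{x<t\}},\qquad u_j^0=f_j^0+d^0 .$$
Thus $u^0_j=U(\sqrt{t^2-x^2})$ for $x<t$, and $u_j^0\in2\pi\mathbb Z$ almost everywhere else.

**Proposition 2.2.** *Fix $T>1$ and write $u_j=f_j+d_j$. Then $(d_j,\partial_td_j)\to(d^0,\partial_td^0)$ in $C([-1,T];H^1\times L^2)$, and $D_\pm d_j(\cdot,0)\to U'\mathbf 1_{\{t>0\}}$ in $L^2(-1,T)$.*

*Proof.* In the closed light cone, $d^0$ is a smooth function of $t^2-x^2$ that vanishes on the characteristic $x=t$. Hence $D_+D_-d^0=-\sin u_j^0$ in distributions. Also $\partial_xd^0(t,0)=0$.

The differences $d_j-d^0$ therefore solve the wave equation with source $\sin u_j^0-\sin u_j$. They agree at the vertex, where their weighted flux is $Zg$. Their data at $t=-1$ tend to $0$, because $\gamma(1-v)=O(1/\gamma)$ makes the data of $f_j$ and $\delta_{j1}\mathbf K$ differ by $O(\gamma^{-1/2})$.

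Integration along characteristics bounds the norms in the statement by the size of these data, the $L^1_tL^2_x$ norm of the source, and $\|Zg\|_{L^2_t}$. Moreover,
$$\|\sin u_j-\sin u_j^0\|\le\|d_j-d^0\|+C\gamma^{-1/2},\qquad |g|\le C(1+\|d_1-d^0\|_{H^1}).$$
Gronwall's inequality finishes the proof. ∎

In particular, $g\to U$ uniformly on $[\varepsilon,T]$, and
$$q_j(t,0)=4A_j\gamma\operatorname{sech}(\gamma t)+\tilde q_j(t),\qquad \tilde q_j\to U'\mathbf 1_{\{t>0\}}\ \text{ in }L^2(-1,T),\tag{2.1}$$
$$E_j(1)=8A_j^2\gamma+O(\gamma^{1/2}).\tag{2.2}$$
For $1\le t\le T$, both $u_j-u_j^0$ and $p_j-D_+d^0$ tend to $0$ in $L^2$. We have $\partial_t(\frac12p^2+W)=\partial_x(\frac12p^2-W)$, and $D_+d^0$ vanishes on $x=t$. Hence, uniformly on $[1,T]$,
$$E_j^-(t,0)\to\int_0^t\big(W(U)-\tfrac12U'^2\big)d\rho=t\,e(t).\tag{2.3}$$
So $E^-$ stays bounded although the energy diverges.

## 3. Spectral study on a half-line

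In this section and the next we work on a single edge and impose no boundary condition. Let
$$J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad Q_0=\begin{pmatrix}0&0\\0&1\end{pmatrix},\qquad Q_u=e^{-uJ/2}Q_0e^{uJ/2}.$$
The matrix $Q_u$ is the orthogonal projection onto $(-\sin\frac u2,\cos\frac u2)$, and $\|Q_u-Q_0\|=|s|$. We use the Lax pair
$$D_-\psi=\big(i\lambda Q_0-\tfrac12qJ\big)\psi,\qquad D_+\psi=i\lambda^{-1}Q_u\psi .\tag{3.1}$$
Since $\partial_uQ_u=-\frac12[J,Q_u]$ and $[Q_0,Q_u]=\frac12(\sin u)J$, its compatibility condition is $D_+q=-\sin u$. For $\varphi=e^{uJ/2}\psi$ the system becomes
$$D_-\varphi=i\lambda Q_{-u}\varphi,\qquad D_+\varphi=\big(i\lambda^{-1}Q_0+\tfrac12pJ\big)\varphi .\tag{3.2}$$
From (3.1),
$$D_-|\psi|^2=-2\operatorname{Im}\lambda\,|Q_0\psi|^2,\qquad D_+|\psi|^2=2\operatorname{Im}\lambda\,|\lambda|^{-2}|Q_u\psi|^2 .\tag{3.3}$$

The half-difference of the equations (3.1) is the *$x$-equation*. Its matrix has trace $-ik$, and it involves only the state $(u,\partial_tu)$ at one time. The half-sum is the *$t$-equation*, whose matrix has trace $i\omega$.

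**Proposition 3.1.** *Consider a finite energy state on a half-line or on $\mathbb R$, and let $\lambda\in\mathbb H$.*

(a) *The $x$-equation has a unique solution $\psi=(a,b)$ that tends to $e_1$ as $x\to+\infty$. It is holomorphic in $\lambda$, and every solution bounded at $+\infty$ is a multiple of it. The function $|\psi|$ is nondecreasing in $x$, so $0<|\psi|\le1$.*

(b) *Put $M=-\log|\psi(x,\cdot)|$ and $\nu=\nu[M]$. Then $\nu$ is a positive measure on $\mathbb R$, and*
$$\overline M=\tfrac12e^{-|\cdot|}*\nu,\qquad \int e^{\pm y}d\nu=E^\pm,\qquad \sup_\theta\int_{-R}^RM\,dy\le C_RE^- .\tag{3.4}$$

(c) *On $\mathbb R$ we have $\psi\to a^\infty(\lambda)e_1$ as $x\to-\infty$, and (b) holds for $M=-\log|a^\infty|$ with the total $E^\pm$.*

*Proof.* The equation and the normalization can be written as
$$b(x)=-\int_x^\infty e^{ik(x'-x)}G(x')\,dx',\qquad a(x)=1-\int_x^\infty\Big(\frac q4b+\frac i{2\lambda}(Q_u\psi)_1\Big),$$
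where $G=-\frac q4a+\frac i{2\lambda}((Q_u-Q_0)\psi)_2$. On a half-line of small energy this is a contraction for $(a,b)\in L^\infty\times L^2$, locally uniformly in $\lambda$. The Wronskian of two independent solutions grows like $e^{x\operatorname{Im}k}$, which gives uniqueness. Monotonicity follows from (3.3). This proves (a).

Since $|\psi|\le1$, we have $\|G\|\le\|q\|+|\lambda|^{-1}\|s\|$ and
$$\|b\|\le\frac{\|G\|}{\operatorname{Im}k},\qquad\|b\|_\infty\le\frac{\|G\|}{\sqrt{\operatorname{Im}k}},\qquad\|a-1\|_\infty\le\|q\|\|b\|+\frac{\|s\|(\|s\|+\|b\|)}{|\lambda|}.\tag{3.5}$$
On $\mathbb R$ this gives $b\in H^1$ and $a'\in L^1$, hence the limit in (c).

Let $\lambda=i\sigma$ with $\sigma\to\infty$. By (3.5), $\psi\to e_1$ uniformly, and so $ikb\to-q/4$ in $L^2$. By (3.3),
$$1-|\psi(x)|^2=\sigma\int_x^\infty\big(|b|^2+\sigma^{-2}|Q_u\psi|^2\big)=\frac{\frac14\|q\|^2+\|s\|^2+o(1)}\sigma=\frac{E^++o(1)}{2\sigma}.$$
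Thus $\sigma M(i\sigma)\to E^+/4$. The same computation for (3.2) gives $M(i\sigma)/\sigma\to E^-/4$ as $\sigma\to0$. Since $M$ is nonnegative and superharmonic, Lemma A.1(b) gives (3.4). ∎

For example, a kink of velocity $\tanh y_0$ on $\mathbb R$ has $\nu=8\delta_{y_0}$. In general the energy equals $\int\cosh y\,d\nu$.

Now let $u$ be a finite energy solution for $x\ge0$. For points $z_i=(t_i,x_i)$, let $S(z_1\to z_2;\lambda)$ be the transfer matrix of (3.1). It is holomorphic for $\lambda\neq0$ and unitary for real $\lambda$.

The matrix $S$ does not depend on the polygonal path used. To see this at our regularity, approximate the initial state and the trace $q(\cdot,0)\in L^2_{\rm loc}$ by smooth data, with $p$ and $q$ vanishing near the corner. The approximating solutions have Lipschitz $p,q$, and the coefficients of (3.1) converge in $L^1$ along every segment.

As $x\to\infty$, we have $S((t_1,x)\to(t_2,x))\to\operatorname{diag}(1,e^{i\omega(t_2-t_1)})$. By the uniqueness in (a), the function $\psi(t,x,\lambda)$ therefore solves both equations (3.1). We write $M(z)$ and $\nu(z)$ for the objects of Proposition 3.1 at $z=(t,x)$.

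## 4. A no-return criterion for outgoing waves

We first bound the transfer matrix independently of the elapsed time.

**Lemma 4.1.** *Suppose $E^-(t,0)\le B$ for $t_1\le t\le t_2$, and let $v_*=(x_2-x_1)/(t_2-t_1)$ satisfy $|v_*|\le2$. Let $Y$ be a compact interval and $c_0>0$. If $\tanh y-v_*\ge c_0$ on $Y$, then*
$$\log\|S(z_1\to z_2;\lambda)\|\le C\sin\theta\qquad(y\in Y).$$
*If $v_*-\tanh y\ge c_0$ on $Y$, the same bound holds for $S(z_2\to z_1;\lambda)$. The constant $C$ depends only on $B$, $Y$ and $c_0$.*

*Proof.* We treat the first case. The second follows by traversing the segment backwards. Enlarge $Y$ to an interval $Y'$ on which the hypothesis holds with $c_0/2$, and put $\kappa=\frac12c_0\sin\theta$ and $h=\log\|S\|$.

*Step 1: triangular form.* Along $z_1+\tau(1,v_*)$ the system reads $\psi'=\mathcal B\psi$, with
$$\operatorname{Re}\operatorname{tr}\mathcal B=-\operatorname{Im}(\omega-v_*k)\le-\kappa,\qquad\|\mathcal B+\mathcal B^*\|\le C\kappa .$$
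Let $M(\tau)$ be the value of $M$ along the segment. Then $|M'|\le C\kappa$.

Pass to the $SU(2)$ frame whose first vector is $\psi/|\psi|$. The new generator is upper triangular, with first diagonal entry $-M'$. Its trace is unchanged and its Hermitian part is unitarily conjugated, so its off-diagonal entry is at most $C\kappa$ in modulus. Solving the triangular system up to the final parameter $\tau_2$, and using $M\ge0$, we get
$$\|S\|\le e^{M(0)}+e^{M(\tau_2)-\kappa\tau_2}+C\kappa\int_0^{\tau_2}e^{2M(\tau)-\kappa\tau}d\tau .$$
Hence $h\le C+2H$, where $H=\max_{0\le\tau\le\tau_2}(M(\tau)-\kappa\tau/4)\ge0$.

*Step 2: an averaged bound on $H$.* Extend $M$ as a constant beyond $\tau_2$. Let the maximum be attained at $\tau_0$, and put $H_0=M(\tau_0)\ge H$. Then $\kappa\tau_0\le4H_0$, and $M\ge H_0/2$ on $[\tau_0,\tau_0+cH_0/\kappa]$. Therefore
$$\int_0^\infty\frac{M(\tau)\,\kappa\,d\tau}{(1+\kappa\tau)^{3/2}}\ge\frac{cH_0^2}{(1+H_0)^{3/2}}\ge c\,(H^{1/2}-1).$$
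The weight on the left has integral $2$ and does not depend on $y$. Integrating over $Y'$ and using (3.4) gives $\int_{Y'}H^{1/2}dy\le C$ for every $\theta$. Thus
$$\int_0^\pi\!\!\int_{Y'}(h^+)^{1/2}\,dy\,d\theta\le C.$$

*Step 3: a pointwise bound.* The function $h^+$ is continuous, is subharmonic in $\mathbb H$, and vanishes for real $\lambda$. Its extension by zero across the real axis is therefore subharmonic. By Lemma A.2, $h^+\le C$ for $y$ in a neighborhood of $Y$ and $0\le\theta\le\pi$. Comparison with a harmonic function on this rectangle, vanishing on the sides $\theta=0,\pi$, gives $h\le C\sin\theta$ on $Y$. ∎

We call a smooth function $w(y)$ an *outgoing weight* if $0\le w\le\cosh y$, if $w=0$ on $(-\infty,y_w]$ for some $y_w>0$, and if for large $y$ either $w=\frac12e^y$ or $w=\cosh y$. Then $w-w''$ has compact support in $[y_w,\infty)$, and $\cosh y-w\le C_we^{-y}$.

**Proposition 4.2.** *Let $|x_2-x_1|\le t_2-t_1$. Put $h=\log\|S(z_1\to z_2)\|$ and*
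$$\mathcal D=h+M(z_2)-M(z_1)=\log\frac{\|S\|\,|\psi(z_1)|}{|S\psi(z_1)|}\ \ge0 .$$
*Then, for every outgoing weight $w$,*
$$\int w\,d\nu(z_2)\ge\int w\,d\nu(z_1)-\int|w-w''|\,\overline{\mathcal D}\,dy .\tag{4.1}$$
*Moreover,*
$$h\le(t_2-t_1)e^{-y}\sin\theta,\qquad-\overline h(y)\le\tfrac12e^{-y}\big(E^+(z_2)-E^+(z_1)\big).\tag{4.2}$$

*Proof.* The first bound in (4.2) follows from (3.3). Put $F=-\overline h$. By Lemma A.1(a), $F-F''\ge0$. So $e^y(F-F')$ is nondecreasing, and has a limit $L\in(-\infty,\infty]$ as $y\to\infty$.

Since $\mathcal D\ge0$, we have $F\le\overline M(z_2)-\overline M(z_1)$. With (3.4) and the bound on $h$, this gives $F=O(e^{-y})$. Hence
$$e^{-y}F(y)=\int_y^\infty e^{-2y'}\,e^{y'}(F-F')(y')\,dy' .$$
It follows that $e^yF\le L/2$ and $e^yF\to L/2$. By (3.4), $e^y\overline M\to E^+/2$. Therefore
$$L\le E^+(z_2)-E^+(z_1),$$
which proves (4.2).

Also by (3.4), $e^y(\overline M-\overline M')\to E^+$. Two integrations by parts give
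$$\int w\,d\nu(z_i)=\tfrac12E^+(z_i)+\int(w-w'')\overline M(z_i),\qquad0\le\int w\,(F-F'')=\tfrac12L-\int(w-w'')\overline h .$$
Combining these three relations,
$$\int w\,d\nu(z_2)-\int w\,d\nu(z_1)\ge\tfrac12\big(E^+(z_2)-E^+(z_1)-L\big)+\int(w-w'')\overline{\mathcal D}.$$
This implies (4.1). ∎

The defect $\mathcal D$ vanishes when $\psi(z_1)$ is the direction most expanded by $S$. We shall see that it is small if the solution is quiet for a while after $z_1$, whatever happens later.

## 5. Global dynamics after the collision

### 5.1 The spectrum of the Painlevé wave

System (3.2) makes sense for the discontinuous field $u^0_j$, because it does not involve $q$. For $t>0$ its coefficients do not depend on $j$. Let $\varphi^0=(\alpha,\beta)$ be the solution of its $x$-equation that equals $e_1$ for $x\ge t$. Let $\varpi(\lambda)$ be the harmonic measure of $\mathbb R\setminus[-1,1]$ in $\mathbb H$.

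**Lemma 5.1.** *As $t\to\infty$, we have $\beta(t,0,\lambda)\to0$ and $-\log|\varphi^0(t,0,\lambda)|\to\frac\pi8I\varpi(\lambda)$, locally uniformly in $\mathbb H$. Moreover, $\nu[\frac\pi8I\varpi]=I\mathbf 1_{\{y>0\}}dy$.*

*Proof.* Since $p=0$ on $x=t$, the function $\varphi^0$ solves both equations (3.2) in the light cone. Put $\xi_\pm=t\pm x$. The field depends only on $\xi_-\xi_+$, so the first equation in (3.2) gives
$$\varphi^0(\xi_-,\xi_+,\sigma\lambda)=\varphi^0(\sigma\xi_-,\xi_+/\sigma,\lambda),\qquad\sigma>0 .$$
We differentiate at $\sigma=1$, $x=0$, and use (3.3):
$$\partial_y|\varphi^0|^2=-t\,\partial_x|\varphi^0|^2=-t\operatorname{Im}\lambda\,\big(|Q_{-V}\varphi^0|^2+|\lambda|^{-2}|\beta|^2\big).\tag{5.1}$$

As in §3,
$$\beta(x)=-\int_x^\infty e^{ik(x'-x)}G\,dx',\qquad G=-\tfrac14p\alpha-\tfrac{i\lambda}2\big((Q_{-u}-Q_0)\varphi^0\big)_2 .$$
Let $\lambda$ stay in a compact subset of $\mathbb H$. The function $G$ is bounded, and by Lemma 2.1 it is $O(t^{-1/2})$ for $x\le t/2$. For $x\le t/4$ we deduce that $\beta=O(t^{-1/2})$ and $\partial_x\alpha=O(t^{-1})$, and then that
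$$G=-\tfrac14\big(V'(t)+i\lambda V(t)\big)\alpha(t,0)+O\big(t^{-3/2}(1+x^2)\big).$$
Hence at $x=0$, up to errors $O(t^{-3/2})$,
$$\beta=-\frac{\lambda V-iV'}{4k}\,\alpha,\qquad|Q_{-V}\varphi^0|=\Big|\frac V2\alpha+\beta\Big|=\frac{|\lambda^{-1}V-iV'|}{4|k|}\,|\alpha| .$$
When these are inserted in (5.1), the terms in $VV'$ cancel. Since $t(V^2+V'^2)\to2I$, we obtain
$$\partial_y|\varphi^0|^2=-\frac I4\,\frac{\operatorname{Im}k}{|k|^2}\,|\varphi^0|^2+o(1).$$

For $|\lambda|\le1$, the analogue of (3.5) for (3.2) gives $1-|\varphi^0|^2\le C|\lambda|/\sin\theta$. This bound is uniform in $t$, because $E^-=te(t)$ is bounded. We may therefore integrate along rays from $\lambda=0$. The claimed limit follows because $\partial_y\varpi=\operatorname{Im}k/(\pi|k|^2)$ and $\varpi(0)=0$.

Finally, integration by parts in $\theta$ shows that a bounded harmonic function $F$ has $\nu[F]=\frac4\pi(F(e^y)+F(-e^y))\,dy$. ∎

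For fixed $T$, Proposition 2.2 gives $\varphi_j(T,0,\cdot)\to\pm\varphi^0(T,0,\cdot)$ locally uniformly in $\mathbb H$. Indeed, the coefficients of (3.2) converge in $L^1(0,T+1)$, and $E_j^-(T,T+1)\to0$.

Choose $T_n\to\infty$ so slowly that this convergence persists at $T=T_n$, and that the errors in Proposition 2.2 and (2.3), taken with $T=2T_n$, are $o(1/T_n)$. Put $T_n'=T_n+T_n^{1/4}$.

By Lemmas 5.1 and A.1(c), $\nu_j(T_n,0)\to I\mathbf 1_{\{y>0\}}dy$ vaguely. By (2.3),
$$\int e^{-y}d\nu_j(T_n,0)\to I=\int_0^\infty e^{-y}I\,dy,$$
so the finite measures $e^{-y}d\nu_j(T_n,0)$ lose no mass in the limit. Hence, for every outgoing weight,
$$\int(\cosh y-w)\,d\nu_j(T_n,0)\to I\int_0^\infty(\cosh y-w)\,dy .\tag{5.2}$$

### 5.2 The energy does not return

Let $E_j(t;X)$ be the energy of $[0,X]$ on the $j$-th edge, and put $v_w=\tanh(y_w/2)$.

**Proposition 5.2.** *There is $B$ such that $E_j^-(t,0)\le B$ for all $t\ge1$, all $j$ and all large $n$. Also, $\sup_{t\ge2T_n}|g(t)-2\pi m|\to0$. If $w$ is an outgoing weight, $t_n\ge2T_n$ and $0\le X_n\le v_w(t_n-T_n')$, then*
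$$\limsup_{n\to\infty}\sum_jc_j\Big\{E_j(t_n;X_n)+\int(\cosh y-w)\,d\nu_j(t_n,X_n)\Big\}\le\mathbf cI\int_0^\infty(\cosh y-w)\,dy .\tag{5.3}$$

*Proof.* *Step 1.* We prove (5.3) assuming that $E_j^-\le B$ and $|g-2\pi m|\le1$ on $[T_n,t_n]$, for an arbitrary fixed $B$. Fix an edge, and let
$$z_1=(T_n,0),\qquad z_1'=(T_n',0),\qquad z_2=(t_n,X_n),\qquad S=S(z_1\to z_2).$$
Let $\lambda\in\mathbb H$ with $y\in\operatorname{supp}(w-w'')$.

The $t$-equation reads
$$\partial_t\psi=\Big(i\omega Q_0-\frac q4J+\frac i{2\lambda}(Q_u-Q_0)\Big)\psi .\tag{5.4}$$
By Lemma 2.1 and the choice of $T_n$, we have $\int_{T_n}^{T_n'}(|q|+|s|)(t,0)\,dt\to0$. Since $\operatorname{Im}\omega>0$, it follows that $S(z_1\to z_1')\to\operatorname{diag}(1,0)$. By Lemma 4.1, $S(z_1'\to z_2)$ is bounded. Hence $Se_2\to0$.

By Lemma 5.1, $\psi(z_1)=(a,b)$ with $b\to0$ and $|a|$ tending to a positive limit. Therefore
$$\|S\|=|Se_1|+o(1),\qquad|\psi(z_2)|=|\psi(z_1)|\,|Se_1|+o(1).$$
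Along a subsequence, $\psi(z_2)$ converges locally uniformly in $\mathbb H$, and by (3.4) its limit is not identically zero. Thus $\mathcal D\to0$ almost everywhere.

By Lemma 4.1 we have $0\le\mathcal D\le C+M(z_2)$, and $M(z_2)$ converges in $L^1$ by Lemma A.1(c). So the error term in (4.1) tends to $0$:
$$\int w\,d\nu_j(t_n,X_n)\ge\int w\,d\nu_j(T_n,0)-o(1).$$
Since $Zg^2=o(1)$, conservation of energy gives
$$\sum_jc_j\Big\{E_j(t_n;X_n)+\int\cosh y\,d\nu_j(t_n,X_n)\Big\}=\sum_jc_j\int\cosh y\,d\nu_j(T_n,0)+o(1).$$
Subtracting and using (5.2) proves (5.3). The contributions of size $\gamma$ cancel in this subtraction.

*Step 2.* Fix an outgoing weight $w_0\le\frac12e^y$, so that $\cosh y-w_0\ge\frac12e^{-y}$. Choose
$$B>\sup_{t>0}te(t)+\frac{2\mathbf cI}{\min_jc_j}\int_0^\infty(\cosh y-w_0)\,dy .$$
Suppose that, along a subsequence, there is a first time $t_n\ge T_n$ at which $\max_jE_j^-=B$ or $|g-2\pi m|=1$. By the choice of $T_n$, we have $t_n>2T_n$ for large $n$.

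Step 1 with $w=w_0$ and $X_n=0$ gives $\limsup E_j^-(t_n,0)<B$. Next take $X_n=1$ and a weight with $w=\cosh y$ for $y\ge\eta$. The right side of (5.3) is then at most $\mathbf cI\sinh\eta$. Since $\eta>0$ is arbitrary, $E_j(t_n;1)\to0$, and so $\operatorname{dist}(g(t_n),2\pi\mathbb Z)\to0$. Both alternatives are impossible.

The assumptions of Step 1 therefore hold for all times. The argument with $X_n=1$ now gives $g(t_n)\to2\pi m$ for every sequence $t_n\ge2T_n$. ∎

*Proof of Theorem 1.1, parts 1 and 2.* Part 1 follows from Proposition 2.2 for $t\le2T_n$. For $t\ge2T_n$ it follows from Proposition 5.2 and Lemma 2.1.

For part 2, apply (4.1) with $w=w_0$, $z_1=(1,0)$ and $z_2=(t,0)$. Its error term is bounded, by Lemma 4.1 and (3.4). Hence
$$E_j(t)\ge\int w_0\,d\nu_j(t,0)\ge\int w_0\,d\nu_j(1,0)-C\ge E_j(1)-C .$$
This holds on every edge, so conservation of energy gives
$$|E_j(t)-E_j(1)|\le C\qquad(t\ge1).\tag{5.5}$$
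Now use (2.2). ∎

### 5.3 Large rapidities

We use the following result of Satsuma and Yajima [SY]. Let $\zeta\in\mathbb H$. The solution of $\psi'=(2i\zeta Q_0-A_j\operatorname{sech}(\tau)J)\psi$ with $\psi(-\infty)=e_1$ satisfies $\psi(+\infty)=\mathfrak a_j(\zeta)e_1$, where
$$\mathfrak a_j(\zeta)=\frac{\Gamma(\frac12-i\zeta)^2}{\Gamma(\frac12-i\zeta+A_j)\,\Gamma(\frac12-i\zeta-A_j)} .$$
The zeros of $\mathfrak a_j$ in $\mathbb H$ are the simple zeros $\frac i2r_{jl}$, $1\le l\le m_j$. Moreover, $\mathfrak a_j(0)=\cos\pi A_j$, $\mathfrak a_j(\infty)=1$, and $|\cos\pi A|\le|\mathfrak a_j|\le1$ on $\mathbb R$.

**Proposition 5.3.** *If $t_n\ge2$ and $\Lambda_n\to\infty$, then, locally uniformly in $\mathbb H$,*
$$|\psi_j(t_n,0,\Lambda_n\lambda)|-\Big|\mathfrak a_j\Big(\frac{\Lambda_n\lambda}{4\gamma}\Big)\Big|\to0 .$$

*Proof.* Write $S(t_1\to t_2)$ for transfer matrices along $x=0$.

*Step 1: times in $[-1,2]$.* Let $S^0$ be the transfer matrix of
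$$\psi'=\big(\tfrac{i\lambda}2Q_0-A_j\gamma\operatorname{sech}(\gamma t)J\big)\psi .$$
We claim that $S-S^0=O(|\lambda|^{-1/2})$ for large $\lambda$ in a cone, uniformly in $n$ and in $-1\le t_1\le t_2\le2$.

For unit vectors $\xi,\xi'$ put $X(t)=S(t_1\to t)\xi$ and $X^0(t)=S^0(t\to t_2)^*\xi'$. By (3.3) and its analogue for $S^0$, both are bounded, and their second components are $O((\operatorname{Im}\lambda)^{-1/2})$ in $L^2(t_1,t_2)$. By (2.1) and Duhamel's formula,
$$\langle(S-S^0)\xi,\xi'\rangle=\int_{t_1}^{t_2}\Big\langle\Big(-\frac{\tilde q_j}4J+\frac i{2\lambda}Q_u\Big)X,X^0\Big\rangle dt .$$
Each term of $\langle JX,X^0\rangle$ contains a second component, and $\tilde q_j$ is bounded in $L^2$. This proves the claim.

The quantity $E_j^+(-1,0)$ is bounded, because the kink is incoming. So (3.5) gives $\psi_j(-1,0,\Lambda_n\lambda)\to e_1$. The potential $\gamma\operatorname{sech}\gamma t$ has exponentially small integral over $|t|\ge\frac12$. At the spectral parameter $\Lambda_n\lambda$ we conclude that
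$$\psi_j(1,0)=\mathfrak a_j\Big(\frac{\Lambda_n\lambda}{4\gamma}\Big)e_1+o(1),\qquad S(1\to2)e_2=o(1).\tag{5.6}$$

*Step 2: later times.* Let $h=\log\|S(1\to t_n)\|$. By Lemma 4.1, $h\le C\sin\theta$ on $|\lambda|=2$. Also $h=0$ on the real axis, and $\limsup_{\lambda\to\infty}h\le0$ by (4.2). The maximum principle gives
$$h\le Ce^{-y}\sin\theta\qquad(|\lambda|\ge2).$$
The same bound holds for $\log\|S(2\to t_n)\|$. In the other direction, (4.2), (5.5) and the bound on $E^-$ give $-\overline h\le Ce^{-y}$.

Thus $S(1\to t_n;\Lambda_n\lambda)$ is a normal family. Every limit $S_*$ has $\|S_*\|\le1$, and in fact $\|S_*\|\equiv1$ by Fatou's lemma. By (5.6), $S_*e_2=0$. So $|S_*e_1|\equiv1$, and the first relation in (5.6) finishes the proof. ∎

Put $y_{jl}=\log(2\gamma r_{jl})$.

**Corollary 5.4.** *There is $C_0>0$, depending only on the $c_j$, such that for each $\eta\in(0,1]$ and all large $n$,*
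$$\nu_j(t,0)\big([y-\eta,y+\eta]\big)\le C_0\eta+8\,\#\{l:|y-y_{jl}|\le2\eta\}\qquad(t\ge2T_n,\ y\in\mathbb R).$$

*Proof.* It suffices to consider sequences $(t_n,y_n)$ of three kinds.

If $y_n\to-\infty$, the left side is at most $e^{y_n+1}B$, which tends to $0$.

Suppose $y_n$ is bounded. Use (5.3) with $X_n=0$ and $w=(1-\phi)\chi\cosh y$. Here $0\le\phi\le1$ is a test function, and $\chi$ is a smooth cutoff increasing to $\mathbf 1_{\{y>0\}}$. This shows that every vague limit of $c_j\nu_j(t_n,0)$ is at most $\mathbf cI\mathbf 1_{\{y>0\}}dy$.

Suppose $y_n\to+\infty$. Take $\Lambda_n=e^{y_n}$, and assume $\Lambda_n/(4\gamma)\to\sigma\in[0,\infty]$. By Proposition 5.3 and Lemma A.1(c), the measures $\nu_j(t_n,0)$ translated by $-y_n$ converge vaguely to $\nu[-\log|\mathfrak a_j(\sigma\,\cdot)|]$. The function $\mathfrak a_j(\sigma\,\cdot)$ is constant when $\sigma$ is $0$ or $\infty$. The limit measure has an atom of mass $8$ at each finite limit of $y_{jl}-y_n$. The rest of it has density at most $-\frac8\pi\log|\cos\pi A|$. ∎

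**Remark 5.5.** Take $t_n=T_n$ in Proposition 5.3 and let $\Lambda_n\to\infty$ slowly. Comparison with Lemma 5.1 gives $I=-\frac8\pi\log|\cos\pi A|$. This agrees with the classical connection formula for (1.3) [IN].

## 6. The outgoing kinks

### 6.1 Profiles at infinite time

Fix one solution on one edge, with energy bounded for $t\ge1$. A *profile* is a finite energy state on $\mathbb R$ obtained as a limit of $(u,\partial_tu)(t_i,x_i+\cdot)$, where $t_i\to\infty$, $x_i\to\infty$ and $x_i/t_i\to v_*\in[0,1]$. The convergence is locally uniform for $u$, and weak in $L^2_{\rm loc}$ for its derivatives. We denote the objects of Proposition 3.1 for a profile by $\psi^\infty$, $a^\infty$ and $\nu^\infty=\nu[-\log|a^\infty|]$.

**Lemma 6.1.**

(a) *If $v_*=\tanh y_0$, then $\nu^\infty=\mu\,\delta_{y_0}$ for some $\mu\ge0$. If $v_*=1$, then $\nu^\infty=0$.*

(b) *Suppose $\nu(t_i,0)\to\nu_*$ vaguely. Take finitely many profiles at the same times $t_i$, at positions whose mutual distances diverge. Then the sum of their measures is at most $\nu_*$.*

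(c) *If $t_i'\to\infty$ is any sequence with $\nu(t_i',0)\to\nu_*'$ vaguely, then $\nu^\infty\le\nu_*'$ on $(0,\infty)$.*

*Proof.* We pass to subsequences freely. By (3.4), $\psi(t_i,0)\to\psi_*\not\equiv0$. By Lemma A.1(c), $\nu_*=\nu[-\log|\psi_*|]$.

The functions $\psi(t_i,x_i+x,\lambda)$ converge locally uniformly to a bounded solution of the $x$-equation of the profile. This limit equals $c(\lambda)\psi^\infty(x,\lambda)$, where $|c|\le1$. Moreover $c\not\equiv0$, because $|\psi|$ is nondecreasing in $x$.

(a) Arrange that $t_i/t_{i+1}\to0$, and fix $L>0$. The segment from $(t_i,x_i-L)$ to $(t_{i+1},x_{i+1}+L)$ has slope tending to $v_*$. Let $y$ range over a compact interval on which $\tanh y>v_*$. Lemma 4.1 gives
$$|\psi(t_{i+1},x_{i+1}+L)|\le e^{C\sin\theta}|\psi(t_i,x_i-L)|$$
for large $i$, with $C$ independent of $L$. As $i\to\infty$, the same factor $c(\lambda)$ appears on both sides and cancels. Letting $L\to\infty$, we get $|a^\infty|\ge e^{-C\sin\theta}$.

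Where $\tanh y<v_*$, the backward segment from $(t_{i+1},x_{i+1}-L)$ to $(t_i,x_i+L)$ gives the same bound. So on $\{\tanh y\ne v_*\}$ the function $\log|a^\infty|$ is harmonic, and it is $O(\sin\theta)$ locally in $y$. Applying Lemma A.1(a) with both signs shows that $\nu^\infty=0$ there.

(b) Let $x_i^r$ be the positions and $a_r^\infty$ the corresponding functions. Monotonicity of $|\psi|$ gives, for large $i$,
$$|\psi(t_i,0)|\le\prod_r\frac{|\psi(t_i,x_i^r-L)|}{|\psi(t_i,x_i^r+L)|}.$$
Hence $|\psi_*|\le\prod_r|a_r^\infty|$. The quotient $\psi_*/\prod_ra_r^\infty$ is therefore holomorphic, with norm at most $1$. Apply Lemma A.1(a) to minus the logarithm of its norm.

(c) Arrange that $t_i/t_i'\to0$ and $\psi(t_i',0)\to\psi_*'$. The segment from $(t_i,x_i-L)$ to $(t_i',0)$ has slope tending to $0$. Lemma 4.1 gives $|\psi_*'|\le e^{C\sin\theta}|a^\infty|$, locally in $y>0$. We conclude as in (b). ∎

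We call $\mu$ the *mass* of the profile, $y_0$ its *rapidity*, and $\mathcal Q=(u(+\infty)-u(-\infty))/2\pi\in\mathbb Z$ its *charge*. The next lemma is Bogomolny's argument [B] in a moving frame.

**Lemma 6.2.** *Every profile satisfies $\mu\ge8|\mathcal Q|$ and $\operatorname{dist}(u,2\pi\mathbb Z)\le C\sqrt\mu$. If $|\mathcal Q|=1$, then*
$$\inf_{x_0}\big\|u-u(+\infty)+\mathcal Q\,K\big((x_0-\cdot)\cosh y_0\big)\big\|_\infty$$
*tends to $0$ as $\mu\to8$, uniformly over all such profiles.*

*Proof.* By (3.4), $E^\pm=\mu e^{\pm y_0}$. For any measurable $\sigma(x)=\pm1$, expanding the squares gives
$$e^{-y_0}\big\|q+2\sigma e^{y_0}|s|\big\|^2+e^{y_0}\big\|p-2\sigma e^{-y_0}|s|\big\|^2=4\mu-8\int\sigma|s|\,\partial_xu .$$
The choice $\sigma=\operatorname{sgn}\partial_xu$ gives $\int|\sin\frac u2|\,|\partial_xu|\le\mu/2$. This implies the first two claims.

If $|\mathcal Q|=1$, take $\sigma=\mathcal Q$. The right side is then $4(\mu-8)$. For $\tilde u(z)=u(z/\cosh y_0)$, the Cauchy–Schwarz inequality yields
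$$\big\|\tilde u'-2\mathcal Q|\sin\tfrac{\tilde u}2|\big\|^2\le2(\mu-8),\qquad\text{hence}\qquad\int\big(\tfrac12\tilde u'^2+W(\tilde u)\big)\le\mu .$$
Normalize $u(+\infty)=0$ and translate so that $\tilde u(0)=-\mathcal Q\pi$. As $\mu\to8$, $\tilde u$ converges locally uniformly to the solution $-\mathcal QK(-z)$ of the first order equation. This limit has energy $8$, so the tails of $\tilde u$ carry vanishing energy. The convergence is therefore uniform. ∎

### 6.2 Proof of Theorem 1.1, part 3

Fix a small $\eta>0$, then a large $n$, and an edge $j$. Consider the windows
$$\mathcal W_l=[y_{jl}-2\eta,\ y_{jl}+2\eta],\qquad1\le l\le m_j.$$
They are disjoint and lie in $(0,\infty)$. Apply Corollary 5.4 with $\eta$ and with $3\eta$. Every vague limit $\nu_*$ of $\nu_j(t,0)$ as $t\to\infty$ then satisfies
$$\nu_*(\mathcal W_l)\le8+3C_0\eta<16,\qquad\nu_*(\{y\})\le C_0\eta\quad\text{for }y\notin\textstyle\bigcup_l\mathcal W_l .\tag{6.1}$$

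Apply (5.3) with a weight equal to $\cosh y$ for $y\ge\eta$. It shows that, for large $t$, the energy of $[0,v_wt/2]$ is at most $C\eta$. On this interval, therefore, $|u_j-2\pi m|\le C\sqrt\eta$.

Choose $C_1$, independent of $\eta$, so that $C_1\sqrt\eta$ exceeds both this bound and the bound of Lemma 6.2 for $\mu=3C_0\eta$. Call a point *active* if $\operatorname{dist}(u_j,2\pi\mathbb Z)\ge C_1\sqrt\eta$ there. For large $t$, active points lie in $x\ge v_wt/2$. By finite speed of propagation they also lie in $x\le t+O(1)$.

*Extraction of profiles.* Let $t_i\to\infty$ be arbitrary. A unit interval around an active point carries a definite amount of energy, and the total energy is bounded. So, along a subsequence, all active points stay within bounded distance of finitely many mutually diverging active sequences $x_i^r$. We may assume that these define profiles and that $\nu_j(t_i,0)\to\nu_*$.

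By the choice of $C_1$, each of these profiles has mass greater than $3C_0\eta$. By Lemma 6.1(a), (b) and (6.1), its rapidity lies in a window.

*Counting.* Between consecutive profiles, $u_j$ stays near a single multiple of $2\pi$. The charges therefore add up to
$$\delta_{j1}-m=-\operatorname{sgn}(A_j)\,m_j .$$
Since $\mu\ge8|\mathcal Q|$, the bound (6.1) allows at most one charged profile in each window, and only with $|\mathcal Q|=1$. There are $m_j$ windows. So each window contains exactly one charged profile, with $\mathcal Q=-\operatorname{sgn}A_j$ and $8\le\mu\le8+3C_0\eta$. By (6.1), there is no room for any further profile.

*Asymptotic velocities.* The rapidity $y_l^*\in\mathcal W_l$ of this profile does not depend on the sequence $t_i$. Otherwise Lemma 6.1(c) would give a limit measure with two atoms of mass at least $8$ in $\mathcal W_l$, contradicting (6.1). Put $v_{jl}=\tanh y_l^*$. Then
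$$\gamma_{jl}/\gamma=\cosh(y^*_l)/\gamma=r_{jl}+O(\eta).$$

*Conclusion.* For large $t$, let $x_{jl}(t)$ be the largest $x$ such that
$$u_j(t,x)=2\pi\delta_{j1}+\operatorname{sgn}(A_j)(2l-1)\pi .$$
Along the subsequence above, the profiles are ordered by their velocities. Hence $x_{jl}(t_i)$ stays within bounded distance of the $l$-th profile, and $x_{jl}(t_i)/t_i\to v_{jl}$.

Near this profile, Lemma 6.2 shows that $u_j$ is close to the corresponding kink centered at $x_{jl}(t_i)$. Away from the profiles, $u_j$ is within $C_1\sqrt\eta$ of the appropriate multiple of $2\pi$. So the upper limit in part 3, taken along the subsequence, is bounded by a quantity that depends only on $\eta$ and tends to $0$ with $\eta$. The sequence $t_i$ was arbitrary, and the proof is complete. ∎

## 7. Discussion and open problems

The outcome of a fast collision is decided by the single number $A$. The proof uses integrability only inside the edges. After the collision, the vertex enters only through conservation of energy. The results of §4 should therefore be useful for other couplings that do not create energy.

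Several questions remain open.

- For $A=\frac12$, which includes the symmetric star with four edges, and for $A=\frac32$, the solution $U$ is an unstable constant. Lower order terms must then decide the outcome.
- For $Z$ of order one, the limit in §2 is no longer self-similar.
- On the symmetric $\mathcal Y$-junction, two outgoing kinks cost energy at least $16$, which requires $v\ge\sqrt3/2$. We do not determine the exact range of velocities for which the kink is copied.
- The error in part 3 of Theorem 1.1 leaves room for small breathers, which the perturbation in (1.4) may contain. We do not know whether it tends to zero as $t\to\infty$ for the pure incoming kink.

## Appendix A. Two lemmas on subharmonic functions

We use the Riesz representation of nonnegative superharmonic functions in a half-plane, and the usual $L^1_{\rm loc}$ compactness of subharmonic functions; see [AG, H]. Part (a) below is a form of Carleman's formula.

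**Lemma A.1.**

(a) *Let $F$ be superharmonic on $\{y_1<y<y_2\}\subset\mathbb H$. Suppose that $F\ge-C\sin\theta$ locally in $y$ and that $\overline F$ is locally integrable. Then $\nu[F]\ge0$ on $(y_1,y_2)$.*

(b) *Let $M\ge0$ be superharmonic on $\mathbb H$. Suppose that $\sigma M(i\sigma)\to E^+/4$ as $\sigma\to\infty$ and $M(i\sigma)/\sigma\to E^-/4$ as $\sigma\to0$. Then (3.4) holds with $\nu=\nu[M]$.*

(c) *Let $\psi_n:\mathbb H\to\mathbb C^2$ be holomorphic, with $|\psi_n|\le1$ and $\psi_n\to\psi_*\not\equiv0$ locally uniformly. Then $\log|\psi_n|\to\log|\psi_*|$ in $L^1([-R,R]\times(0,\pi))$ for every $R$, and $\nu[-\log|\psi_n|]\to\nu[-\log|\psi_*|]$ vaguely.*

*Proof.* (a) Adding a multiple of $\operatorname{Im}\lambda$ does not change $\nu[F]$, so we may assume $F\ge0$. Let $\phi(y)\ge0$ be a test function. Let $s_\tau(\theta)=\sin\frac{\pi(\theta-\tau)}{\pi-2\tau}$ on $[\tau,\pi-\tau]$, extended by zero. As measures, $s_\tau''\ge-(\frac\pi{\pi-2\tau})^2s_\tau$. Test $\Delta F\le0$ against mollifications of $\phi s_\tau$ and let $\tau\to0$. This gives $\int(\phi-\phi'')\overline F\ge0$.

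(b) The Green function of $\mathbb H$ with pole at $\zeta=e^{y'+i\theta'}$ is
$$\mathcal G=\frac12\log\Big(1+\frac{2\sin\theta\sin\theta'}{\cosh(y-y')-\cos(\theta-\theta')}\Big)=2\sum_{n\ge1}\frac{e^{-n|y-y'|}}n\sin n\theta\,\sin n\theta' .$$
Put $\mathcal K=\mathcal G/(8\sin\theta')$, extended by continuity to real $\zeta\ne0$. The Riesz representation reads
$$M(\lambda)=\int\mathcal K(\lambda,\zeta)\,d\tilde\nu(\zeta)+b_1\operatorname{Im}\lambda+b_2\operatorname{Im}(-1/\lambda),$$
with $\tilde\nu\ge0$ and $b_1,b_2\ge0$. The kernel satisfies
$$\overline{\mathcal K}=\tfrac12e^{-|y-y'|},\qquad\int_Y^{Y+1}\mathcal K\,dy\le Ce^{-|Y-y'|},\qquad\mathcal K(\lambda,\zeta)\ge c(\lambda)e^{-|y'|}.\tag{A.1}$$
The middle bound is uniform in $\theta$ and $\theta'$. For $|Y-y'|\le2$ it follows from $\int_{\mathbb R}\mathcal G\,dy=2\min(\theta,\theta')(\pi-\max(\theta,\theta'))$. The remaining assertions are read off from the two formulas for $\mathcal G$.

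The hypotheses force $b_1=b_2=0$. By (A.1), $\overline M=\frac12e^{-|\cdot|}*\nu$, where $\nu$ is the image of $\tilde\nu$ under $\zeta\mapsto y'$. Hence $\nu=\nu[M]$.

The integral $\int_Y^{Y+1}e^y\mathcal K(ie^y,\zeta)\,dy$ is at most $Ce^{y'}$, and it tends to $e^{y'}/4$ as $Y\to\infty$. Fatou's lemma and then dominated convergence give $\int e^{y}d\nu=E^+$. The identity for $E^-$ is symmetric. The last bound in (3.4) follows from (A.1).

(c) Choose $\lambda_0$ with $\psi_*(\lambda_0)\ne0$, and put $M_n=-\log|\psi_n|$. The representation and (A.1) give
$$\sup_\theta\int_{-R}^RM_n\,dy\le CM_n(\lambda_0)\le C .$$
So thin strips near $\theta=0,\pi$ contribute uniformly little. In the interior we have $L^1_{\rm loc}$ convergence. The positive measures $\nu[M_n]$ then converge as distributions, and hence vaguely. ∎

**Lemma A.2** (Hardy–Littlewood)**.** *If $F\ge0$ is continuous and subharmonic near a closed disc $\mathbb D_R$ of radius $R$, then $\sup_{\mathbb D_{R/2}}F\le CR^{-4}\big(\int_{\mathbb D_R}F^{1/2}\big)^2$.*

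*Proof.* For $r<r'\le R$, the mean value inequality and Young's inequality give
$$\sup_{\mathbb D_r}F\le\frac C{(r'-r)^2}\Big(\sup_{\mathbb D_{r'}}F\Big)^{1/2}\int_{\mathbb D_R}F^{1/2}\le\frac1{32}\sup_{\mathbb D_{r'}}F+\frac C{(r'-r)^4}\Big(\int_{\mathbb D_R}F^{1/2}\Big)^2 .$$
Iterate along the radii $R(1-2^{-i})$, $i\ge1$. ∎
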